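# The Liouville theorem for plurisubharmonic functions under nonnegative Ricci curvature

Claude

*Autonomous unpublished manuscript*

## Introduction

Manifolds are connected, $n$ is the complex dimension, and "psh" means plurisubharmonic. We write $r$ for the distance from a fixed point and $B(R)$ for the ball of radius $R$ about that point.

Ni [Ni] asked the following question.

> On a complete noncompact Kähler manifold with $\mathrm{Ric}\ge0$, is every psh function $u\le o(\log r)$ constant?

**Known results.** Ni proved that such a function satisfies $(i\partial\bar\partial u)^n=0$. Ni and Tam [NT, Theorem 0.2] proved that it is constant if the bisectional curvature is nonnegative. Liu [Liu] weakened this hypothesis to nonnegative holomorphic sectional curvature. Ni and Niu [NN] weakened it to nonnegative Ricci and orthogonal bisectional curvature. The dimension bound $C(n)d^n$ for holomorphic functions of growth order $d$ was recently proved under $\mathrm{Ric}\geq0$ alone [W]. To my knowledge, Ni's question has remained open for every $n\ge2$, even for bounded functions on surfaces.

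We answer the question negatively in every dimension $n\ge3$. In dimension two we prove a Liouville theorem assuming only $\mathrm{Ric}\ge0$.

**Theorem A.** *For $n\ge4$ let $M=\mathbb C^n$. For $n=3$ let $M$ be the total space of the canonical bundle of $\mathbb P^2$ blown up at two points. Then $M$ has a complete Kähler metric with $\mathrm{Ric}\ge0$ and a nonconstant smooth psh function $u$ with*
$$0\le u=o(\log r).$$
*The Ricci curvature is positive everywhere if $n\ge4$, and off the zero section if $n=3$. Given any increasing function $\lambda(r)\to\infty$, one can also arrange that for large $r$*
$$|\mathrm{Rm}|\le \lambda(r)\,r^{-2},\qquad \operatorname{Vol}B(r)\ge r^{2n}/\lambda(r).$$

**Theorem B.** *There are absolute constants $\alpha,\delta>0$ such that the following hold on every complete Kähler surface with $\mathrm{Ric}\ge0$.*

1. *If $u\le0$ is psh on $B(3R)$ and $\int_{B(3R)}|u|\le\alpha\operatorname{Vol}B(R)$, then*
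$$\operatorname{Vol}\big(\{u\le-j\}\cap B(R)\big)\le e^{-j}\operatorname{Vol}B(R),\qquad j=1,2,\dots$$
2. *Every psh function $u\le o((\log r)^\delta)$ is constant. In particular, every psh function that is bounded above is constant.*

Theorem B needs no assumption on volume growth, topology or other curvatures. Section 5 shows that $\lambda$ cannot be replaced by a constant in the curvature bound of Theorem A. I do not decide whether $\delta=1$ works for surfaces, or whether bounded psh functions are always constant when $n\ge3$.

**Methods.** The function in Theorem A comes from the Green function of a Hénon map. The metric is built from Kähler cones whose Reeb field oscillates slowly, and after each swing we change coordinates by a quadratic shear. Slowly varying cones go back to Perelman [P] and Colding–Naber [CN]. Kähler versions with a fixed Reeb field are due to Karmakar and to Dai–Zhang; see [DZ]. The use of iterated shears was suggested by Fornæss's "short $\mathbb C^k$" [F].

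Theorem B(1) is a uniform form of Skoda's integrability theorem. Its proof combines Hörmander's weighted estimate with a De Giorgi-type induction.

## 1. Toric cones

### The varieties

Let $\sigma\subset\mathbb R^n$ be the cone spanned by the following vectors $v_k$. For $n\ge4$, take the standard basis. For $n=3$, take, in cyclic order,
$$(1,0,0),\quad(2,1,-2),\quad(1,2,-2),\quad(0,1,0),\quad(0,0,1).$$
Put $Y=\operatorname{Spec}\mathbb C[\sigma^\vee\cap\mathbb Z^n]$, and let $Y^*$ be the complement of its vertex. For $n\ge4$ we have $Y=M=\mathbb C^n$.

For $n=3$, the cross products of consecutive $v_k$ are
$$(0,2,1),\quad(2,2,3),\quad(2,0,1),\quad(1,0,0),\quad(0,1,0).\tag{1.1}$$
These span the extremal rays of $\sigma^\vee$, and each pairs to $1$ with $(1,1,-1)$. Hence the star subdivision at $(1,1,-1)$ is smooth. It is the fan of the manifold $M$ of Theorem A, and $M\to Y$ contracts the zero section.

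In both cases $\gamma=(1,\dots,1)$ pairs to $1$ with all primitive ray generators. So $\Omega=dz_1\wedge\dots\wedge dz_n$ extends to a nowhere vanishing holomorphic form on $M$.

The functions $z_1,z_2$ are regular on $Y$. Each of the shears
$$z_2\mapsto z_2+\tau z_1^2,\qquad\qquad z_1\mapsto z_1+\tau z_2^2,\tag{1.2}$$
with the other coordinates fixed, defines an action of $(\mathbb C,+)$ on $Y$. Indeed, the first sends $z^m$ to $z^m(1+\tau z_1^2/z_2)^{m_2}$, and $(2,-1,0,\dots,0)$ pairs nonnegatively with every $v_k$ other than $e_2$. The second case is symmetric.

### Cone potentials

On the open orbit put $x_i=\log|z_i|^2$. Gradients and Hessians below are taken in $x$, and "invariant" refers to the compact torus. For $y\in\mathbb R^n$, let $T_y$ be the automorphism $z_i\mapsto e^{y_i/2}z_i$. It acts by $x\mapsto x+y$, and we write $\partial_y$ for the corresponding vector field.

An invariant strictly psh function $\Phi$ has Ricci form $i\partial\bar\partial\psi[\Phi]$, where, with $|\Omega|^2$ suitably normalized,
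$$\psi[\Phi]=-\log\frac{(i\partial\bar\partial\Phi)^n}{|\Omega|^2}=\langle\gamma,x\rangle-\log\det D^2\Phi.$$

For $\xi\in\operatorname{int}\sigma$ put
$$\kappa=\langle\gamma,\xi\rangle-n,\qquad Q=\{m\in\sigma^\vee:\langle m,\xi\rangle=1\}.$$
Let $\beta$ be the barycenter of $Q$ and $h_Q$ its support function.

A *cone potential* for $\xi$ is a smooth, positive, invariant, strictly psh function $P$ on $Y^*$ with $P\circ T_{s\xi}=e^sP$. Since $D^2P\,\xi=\nabla P$, it satisfies $|\partial P|^2=P$ in its own metric. The form $i\partial\bar\partial\log P$ is semipositive, and its kernel is spanned by $Z=\sum\xi_iz_i\,\partial/\partial z_i$.

A reference cone potential $P^0$ is defined by
$$\sum_\mu|z^\mu|^2(P^0)^{-\langle\mu,\xi\rangle}=1,$$
where $\mu$ runs over the generators of the semigroup $\sigma^\vee\cap\mathbb Z^n$. It is the restriction to $Y\subset\mathbb C^N$ of the cone potential of a weighted Sasakian sphere. The definition shows that $\nabla\log P^0\in Q$ and that $\log P^0-h_Q$ is bounded.

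**Lemma 1.** *Suppose that*
$$n\langle\beta,v_k\rangle<1\quad\text{for all }k.\tag{1.3}$$
*Then $\kappa>0$, and there is a cone potential $P$, depending smoothly on $\xi$, with $\psi[P]=\kappa\log P^0+\mathrm{const}$.*

*Proof.* We follow the toric continuity method of Wang–Zhu [WZ], in its Sasakian form [FOW]. The role of the barycenter is as in [Li].

By (1.3), $\gamma-n\beta\in\operatorname{int}\sigma^\vee$. Pairing with $\xi$ gives $\kappa>0$.

Write $P=P^0e^f$, with $f$ an invariant function on the link $\{P^0=1\}$. Let $\varphi,\varphi_0$ be the restrictions of $\log P,\log P^0$ to the hyperplane $\gamma^\perp$. Consider the equations
$$\det D^2\varphi=c_0e^{-w},\qquad w=t\varphi+(n+\kappa-t)\varphi_0,\qquad 0\le t\le n,\tag{1.4}$$
where $c_0$ makes the total masses agree at $t=0$. On $\gamma^\perp$, $\det D^2P$ is a constant multiple of $e^{n\varphi}\det D^2\varphi$. So $t=n$ is the required equation.

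On the link, (1.4) is the transverse Monge–Ampère equation
$$(\omega^T_0+i\partial\bar\partial f)^{n-1}=e^{F-tf}(\omega_0^T)^{n-1},$$
where $\omega_0^T=i\partial\bar\partial\log P^0$ and $F=\psi[P^0]-\kappa\log P^0+\mathrm{const}$ is smooth. We use two standard facts [EK, FOW]: this equation is solvable at $t=0$, and a $C^0$ bound on $f$ gives bounds on all its derivatives.

A solution has $\mathrm{Ric}^T=t\omega^T+(n+\kappa-t)\omega_0^T>t\omega^T$. By Bochner's formula, the first nonzero eigenvalue of its basic Laplacian exceeds $t$. Thus the linearization is invertible, modulo the usual normalization of constants at $t=0$. It remains to bound $f$ for $t\ge t_0>0$.

The convex function $w$ is uniformly Lipschitz, $\int e^{-w}$ is independent of $t$, and $\det D^2w\ge ce^{-w}$. Let $\ell=w(x_t)$ be its minimum and let $K=\{w\le\ell+1\}$. The set $K$ contains a ball of fixed radius about $x_t$, so $\ell\ge-C$. John's lemma and comparison with a quadratic function give $|K|\le Ce^{\ell/2}$. Convexity gives
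$$\int e^{-w}\le Ce^{-\ell}|K|\le Ce^{-\ell/2}.$$
Hence $\ell$, $|K|$ and $\operatorname{diam}K$ are bounded, and
$$w(x)\ge c|x-x_t|-C.\tag{1.5}$$

Let $\beta_t\in Q$ be the average of $\nabla\log P^0$ with respect to $e^{-w}dx$. By (1.4), the average of $\nabla\log P$ is $\beta$. So $\int\nabla w\,e^{-w}=0$ gives
$$t\beta+(n+\kappa-t)\beta_t=\gamma.$$
(This holds first modulo $\mathbb R\gamma$, and then exactly by pairing with $\xi$.) By (1.3), $\beta_t$ stays in a compact subset of the relative interior of $Q$.

Convexity gives $\langle\nabla\log P^0(x),x\rangle\ge h_Q(x)-C$. Averaging this and using (1.5), we get
$$c|x_t|\le h_Q(x_t)-\langle\beta_t,x_t\rangle\le C.$$
Thus $x_t$ and $\varphi(0)$ are bounded. The Legendre transform $\varphi^*$ has minimum $-\varphi(0)$ and satisfies
$$\int|\nabla\varphi^*|^n=c_0\int|x|^ne^{-w}\le C.$$
Its domain is a fixed $(n-1)$-dimensional polytope, so Morrey's inequality bounds $\varphi^*$. This bounds $\varphi-h_Q$, and hence $f$.

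Finally, the link and its space of invariant functions do not depend on $\xi$. The implicit function theorem along $0\le t\le n$ therefore gives smooth dependence on $\xi$. ∎

## 2. Slowly varying cones

Let $\xi(\theta)$, $\theta\ge-1$, be a smooth path in $\operatorname{int}\sigma$ satisfying (1.3). Assume also that
$$\frac{d}{d\theta}\,\frac{\langle\mu,\xi\rangle}{\kappa}<0\quad\text{for every extremal generator }\mu\text{ of }\sigma^\vee.\tag{2.1}$$
Let $P_\theta$ be the potentials of Lemma 1. After multiplying by a smooth positive function of $\theta$, we may assume
$$|z_1|,|z_2|\le1\quad\text{on }\{P_\theta\le1\}.\tag{2.2}$$

Given a smooth speed $V(\theta)>0$, define $\theta(s)$ by $\theta'=V(\theta)$ and $\theta(0)=-1$. Put
$$L(s)=\int_0^s\xi(\theta(t))\,dt,\qquad\Sigma_s=T_{L(s)}\{P_{\theta(s)}=1\}.$$

**Lemma 2.** *There are positive nonincreasing functions $\eta(\theta)$ and $c(\theta)$ with the following property. If*
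$$V+|V'|+V|V''|+V^2|V'''|\le\eta(\theta),\tag{2.3}$$
*then the hypersurfaces $\Sigma_s$ move strictly outward. The function $\Phi$ equal to $e^s$ on $\Sigma_s$ is smooth and strictly psh, and*
$$\mathrm{Ric}(i\partial\bar\partial\Phi)\ge c(\theta)\,V(\theta)\,\Phi^{-1}\,i\partial\bar\partial\Phi.\tag{2.4}$$
*Moreover, for a nondecreasing function $C(\theta)$ independent of $V$,*
$$\tfrac12\Phi\le|\partial\Phi|^2\le2\Phi,\qquad|\mathrm{Rm}|\le\frac{C(\theta)}{\Phi},\qquad\frac d{ds}\operatorname{Vol}\{1\le\Phi\le e^s\}\ge\frac{e^{ns}}{C(\theta)}.\tag{2.5}$$

*Proof.* Write $p_\theta=\log P_\theta$, and use a dot for $\partial/\partial\theta$. All constants in this proof are locally uniform in $\theta$.

The equation of $\Sigma_s$ is $p_{\theta(s)}(x-L(s))=0$. At any zero, the $s$-derivative of the left side is $-1+\theta'\dot p$, which is negative for small $\eta$. This proves the first assertion and the smoothness of $\Phi$.

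Fix $s_0$. Put $\varepsilon=\theta'(s_0)$, and let $P,p,\xi,\dot\xi$ denote the values at $\theta(s_0)$. Replace $\Phi$ by $e^{-s_0}\Phi\circ T_{L(s_0)}$.

The 4-jet of $\Phi$ along the compact set $\{P=1\}$ is a smooth function of $(\theta,\theta',\dots,\theta^{(4)})(s_0)$. It equals the jet of $P$ when the derivatives of $\theta$ vanish. By (2.3), $\varepsilon\le\eta$ and $\theta^{(k)}=O(\eta\varepsilon)$ for $k=2,3,4$. So the two jets differ by $O(\varepsilon)$, which gives strict plurisubharmonicity and (2.5).

It also follows that the Ricci form is at least $c>0$ on $Z^\perp$, and that its mixed entries between $Z$ and $Z^\perp$ are $O(\varepsilon)$. To prove (2.4), it therefore suffices to show
$$\mathrm{Ric}(Z,\bar Z)=\partial_\xi^2\psi[\Phi]\ge c\varepsilon.\tag{2.6}$$

Up to an error $O(\eta\varepsilon)$, we may compute as if $\theta(s)$ were affine. Expanding the equation of $\Sigma_s$ then gives
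$$\log\Phi=p+\varepsilon h+O(\varepsilon^2),\qquad h=p\,q-\tfrac12p^2\,\partial_{\dot\xi}p,$$
where $q$ is the $\partial_\xi$-invariant function equal to $\dot p$ on $\{P=1\}$. Since $\partial_\xi p=1$, we have $\partial_\xi^2h=-\partial_{\dot\xi}p$.

Let $\Delta_P$ denote the trace of $i\partial\bar\partial$ with respect to $i\partial\bar\partial P$. Then
$$\psi[\Phi]=\psi[P]-\varepsilon\Delta_P(Ph)+O(\varepsilon^2).$$
By homogeneity, $\partial_\xi^2\psi[P]=0$ and the operator $h\mapsto\Delta_P(Ph)$ commutes with $\partial_\xi$. The coefficient of $\varepsilon$ in $\partial_\xi^2\psi[\Phi]$ is therefore
$$\Delta_P(\partial_{\dot\xi}P)=\partial_{\dot\xi}\log\det D^2P=\dot\kappa-\kappa\langle\nabla\log P^0,\dot\xi\rangle.$$
The affine function $m\mapsto\dot\kappa-\kappa\langle m,\dot\xi\rangle$ is positive at the vertices $\mu/\langle\mu,\xi\rangle$ of $Q$, by (2.1). So it has a positive lower bound on $Q$. This proves (2.6) on the open orbit, and everywhere by continuity. ∎

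## 3. Proof of Theorem A

### Step 1. The path of Reeb fields

Put
$$(a_-,a_+)=(6/5,\,13/5)\ \text{ if }n\ge4,\qquad(a_-,a_+)=(13/5,\,27/5)\ \text{ if }n=3.$$
In both cases $a_+-2a_-=1/5$.

Choose a smooth 2-periodic path $(a(\theta),b(\theta))$ in the segment joining $(a_-,a_+)$ to $(a_+,a_-)$. On $[j-\frac14,j+\frac14]$, require it to equal $(a_-,a_+)$ for odd $j$ and $(a_+,a_-)$ for even $j$. Set
$$\xi=(a,b,A,\dots,A),$$
where $A(\theta)$ is determined by $\kappa=\kappa_0e^{K\theta}$. We now choose $K$ and $\kappa_0$.

Up to constant factors, the extremal weights $\langle\mu,\xi\rangle$ are $a$, $b$, and functions of the form $\kappa+d$. For $n\ge4$ we have $d=n-a-b$. For $n=3$, the list (1.1) gives
$$d=3+b-a,\qquad d=3-\tfrac13(a+b),\qquad d=3+a-b.$$
In every case $d$ is periodic and $d\ge1/5$. Thus (2.1) holds once $K$ exceeds the logarithmic derivatives of $a$, $b$ and each $d$.

The vector $n\beta$ is the mean of the probability measure proportional to $e^{-\langle m,\xi\rangle}dm$ on $\sigma^\vee$. As $A\to\infty$, it tends uniformly to $(1/a,1/b,0,\dots,0)$. We have $1/a,\,1/b\le5/6$. For $n=3$, convexity along the segment also gives
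$$\max\Big(\frac2a+\frac1b,\ \frac1a+\frac2b\Big)\le\frac{10}{13}+\frac5{27}<1.$$
So (1.3) holds for all $\theta\ge-1$ if $\kappa_0$ is large. Fix this path. Lemma 2 applies to it.

### Step 2. Filling in the compact part

First take $V=-\nu\theta$ on $[-1,0)$, with $0<\nu<1$ small. Then $\theta(s)=-e^{-\nu s}$. The resulting potential $\Phi$ is defined outside a compact set. It is asymptotic to a torus translate of $P_0$, with relative error $O(e^{-\nu s})$ in all scale-invariant derivatives. Both $\Phi$ and $\psi[\Phi]$ are strictly psh and tend to $+\infty$.

For each of these two functions, take a regularized maximum on a compact shell with $C+\epsilon\sum_\mu|z^\mu|^2$, for suitable $C$ and small $\epsilon$. This gives smooth psh functions $\tilde\Phi,\tilde\psi$ on $M$ that equal $\Phi,\psi[\Phi]$ near infinity. They are strictly psh, except along the zero section when $n=3$.

If $n\ge4$, put $\omega_0=i\partial\bar\partial\tilde\Phi$. If $n=3$, add to this a small multiple of a compactly supported closed $(1,1)$-form that is positive near the zero section. Such a form exists because the normal bundle is negative. In both cases $\omega_0$ is an asymptotically conical Kähler metric.

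We use the following existence theorem [CH, Theorem 2.1]. On an asymptotically conical Kähler manifold of dimension $n\geq2$, and for $F\in C_c^\infty$, there is a Kähler form $\omega_0+i\partial\bar\partial v$ with volume form $e^F\omega_0^n$ and $|\nabla^kv|=O(r^{-1-k})$ for all $k$. It lets us solve
$$(\omega_0+i\partial\bar\partial v)^n=e^{-\tilde\psi}|\Omega|^2.$$
The Ricci form of this metric is $i\partial\bar\partial\tilde\psi$.

Now cut off $v$ on a shell $N\le s\le N+1$. After rescaling, the potential there differs from $\Phi$ by $O(e^{-N})$ in $C^4$. The lower bound (2.4) is at least $c\nu e^{-\nu N}$. So the Ricci form stays positive on the shell if $N$ is large. We obtain a metric with the required Ricci positivity that equals $i\partial\bar\partial\Phi$ for $s\ge N+1$.

Next we alter the speed for $s\ge N+2$ so that $\theta$ passes through $0$. Put $\rho=e^{-\nu(N+2)}$. Fix a smooth function $W>0$ with $W(t)=t$ for $t\ge1$ and $W(t)=\frac12$ for $t\le\frac14$. Set
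$$V(\theta)=\nu\rho\,W(-\theta/\rho)\qquad(-1\le\theta\le\tfrac34).$$
The left side of (2.3) is $O(\nu)$ independently of $\rho$, so (2.3) holds if $\nu$ was chosen small. On $[0,\frac34]$ the speed is the constant $\varepsilon_0=\nu\rho/2$.

### Step 3. Inserting the shears

We choose $\varepsilon_0\ge\varepsilon_1\ge\cdots$ inductively. Let $V=\varepsilon_j$ on $[j-\frac18,j+\frac34]$. On $[j-\frac14,j-\frac18]$, interpolate from $\varepsilon_{j-1}$ to $\varepsilon_j$ with a fixed cutoff function. Condition (2.3) holds as long as each $\varepsilon_j$ is at most a small fixed multiple of $\eta(j+2)$. Define $s_j$ by $\theta(s_j)=j$.

Let $S_j$ be the shear $z_2\mapsto z_2+z_1^2$ for odd $j$, and $z_1\mapsto z_1+z_2^2$ for even $j$. Put $F_j=S_j\circ\dots\circ S_1$ and $F_0=\mathrm{id}$.

Suppose $j$ is odd; the even case is symmetric. The conjugate $T_{-L(s_j)}\,S_j\,T_{L(s_j)}$ is the first shear in (1.2) with coefficient
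$$\tau_j=\exp\big(L_1(s_j)-\tfrac12L_2(s_j)\big).$$
The value of $L$ at $\theta=j-\frac14$ does not depend on $\varepsilon_j$. From then until $s_j$ we have $(L_2-2L_1)'=1/5$, and this period lasts at least $1/(8\varepsilon_j)$. Hence
$$\tau_j\le C_j\,e^{-1/(80\varepsilon_j)},$$
with $C_j$ independent of $\varepsilon_j$.

As $\varepsilon_j\to0$, the rescaled potential $e^{-s_j}\Phi\circ T_{L(s_j)}$ converges smoothly to $P_j$ on fixed shells. By (2.4), its Ricci form is at least $c_j\varepsilon_j$ there.

Fix a cutoff function $\chi$ that is $0$ near $(-\infty,0]$ and $1$ near $[1,\infty)$. On the shell $s_j\le s\le s_j+1$ put
$$\Phi_j=\Phi+\chi(s-s_j)\,(\Phi\circ S_j-\Phi).$$
After rescaling, this perturbation has $C^4$ norm $O(\tau_j)=o(\varepsilon_j)$. So, for small $\varepsilon_j$, the function $\Phi_j$ is strictly psh and has positive Ricci form. It also satisfies $|\log(\Phi_j/\Phi)|\le1$, and it satisfies (2.5) with the constants worsened by at most a factor of $2$.

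Let $D_s\subset Y$ be the compact region enclosed by $\Sigma_s$. For small $\varepsilon_j$,
$$D_{s_j}\subset S_j(D_{s_j+1})\subset D_{s_j+2}.$$
The sets $K_j=F_{j-1}^{-1}(D_{s_j})$ and $K_j'=F_{j-1}^{-1}(D_{s_j+1})$ therefore satisfy $K_j\subset K_j'\subset K_{j+1}$. As $\varepsilon_j\to0$, the regions $D_{s_j}$ exhaust $Y$. We take $\varepsilon_j$ so small that $K_j\supset\{\sum_\mu|z^\mu|^2\le j\}$. Then $\bigcup_jK_j=Y$.

Keep the metric of Step 2 over $K_1$. Outside it, use $i\partial\bar\partial\Psi$, where
$$\Psi=\Phi_j\circ F_{j-1}\ \text{ on }K_j'\setminus K_j,\qquad\Psi=\Phi\circ F_j\ \text{ on }K_{j+1}\setminus K_j'.$$
The pieces match smoothly. This defines a Kähler metric on $M$ with the asserted Ricci positivity.

The function $\Psi$ is proper, and $\frac14\Psi\le|\partial\Psi|^2\le4\Psi$. The upper bound gives completeness and $\sqrt\Psi\le Cr$ at infinity. The lower bound, applied along gradient lines, gives $r\le C\sqrt\Psi$. Thus
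$$\log\Psi=2\log r+O(1).\tag{3.1}$$

Finally, we take $\varepsilon_j$ so small that $\lambda(e^{s_j/3})\ge j\,C(j+2)$. Then (2.5) and (3.1) give the curvature and volume bounds.

### Step 4. The function

Let $H(z_1,z_2)=(z_1^2+z_2,\,z_1)$ be the Hénon map, and use the maximum norm on $\mathbb C^2$. Since $\|H(z)\|\le2\max(1,\|z\|)^2$, the psh functions
$$G_j=2^{-j}\big(\log^+\|H^j\|+\log2\big)$$
decrease to a psh function $G\ge0$.

We have $G(0)=0$. The region $|z_1|\ge\max(4,|z_2|)$ is $H$-invariant, and $\|H(z)\|\ge\|z\|^2/2$ there. So $G>0$ on that region, and $G$ is nonconstant. Pull $G$ back to $M$ by $(z_1,z_2)$.

By induction, $z_1\circ F_j$ and $z_2\circ F_j$ are the two components of $H^j$, in some order. By (2.2) and $a,b\le6$, we have $|z_1|,|z_2|\le e^{3s}$ on $\Sigma_s$. Hence on $K'_{j+1}\setminus K'_j$,
$$G\le G_j\le2^{-j}\big(3\log\Psi+3+\log2\big).$$
By (3.1), $G=o(\log r)$.

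The function $G$ is locally Hölder continuous on $\mathbb C^2$ and pluriharmonic on $\{G>0\}$ [FS]. By interior estimates, each derivative of $G$ is therefore locally bounded on $\{G>0\}$ by a negative power of $G$. So $u=Ge^{-1/G}$, extended by zero, is smooth. The function $te^{-1/t}$ is convex, strictly increasing and at most $t$. Thus $u$ is psh and nonconstant, and $0\le u=o(\log r)$. ∎

## 4. Proof of Theorem B

All constants in this section are absolute.

### Part (1)

Rescale so that $R=1$, and put $d\mu=dV/\operatorname{Vol}B(1)$. Let
$$E_j=\{u\le-j\}\cap B(1+1/j),\qquad m_j=e^{-j-\sqrt j}.$$
We prove that $\mu(E_j)\le m_j$ for all $j\ge1$.

Let $j_0$ be a large absolute constant and take $\alpha=m_{j_0}$. Chebyshev's inequality gives the claim for $j\le j_0$. Suppose it first fails at some $j>j_0$. Write $m=m_j$ and $B'=B(1+\frac1{j-1})$. Then
$$m<\mu(E_j)\le m_{j-1}\le e^2m.$$
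We shall construct a function that is close to $1$ on $E_j$ but is very small in $L^2$, together with its Laplacian. This is impossible in real dimension four.

**The weight.** Put $v_0=\max(u+j,0)$, so that $0\le v_0\le j$. For integers $1\le t\le j/2$, minimality of $j$ gives
$$\mu(\{v_0\le t\}\cap B')\le m_{j-t}\le m\exp\big((1+0.6\,j^{-1/2})\,t\big).\tag{4.1}$$
Define
$$\Theta(t)=(1+0.7\,j^{-1/2})\,t+0.1\,j^{-3/2}t^2.$$
On $[0,j+1]$ we have $0\le\Theta'\le2$ and $\Theta\le j+0.8\sqrt j+2$.

Choose a smooth function $0\le\chi\le1$ with $|\chi'|\le1$, equal to $1$ for $t\le j/4$ and to $0$ for $t\ge j/2-1$. Summing (4.1) over the layers $t-1\le v_0\le t$ gives, for $v=v_0$,
$$\int_{B'}\chi(v)^2e^{-\Theta(v)}d\mu\le Cjm,\qquad\int_{B'}\chi'(v)^2e^{-\Theta(v)}d\mu\le Cje^{-\sqrt j/40}m.\tag{4.2}$$

On a relatively compact open set, a bounded psh function is a decreasing limit of smooth functions $v$ with $i\partial\bar\partial v\ge-\omega$ [BK]. Apply this to $v_0$ near $\overline{B(5/2)}$, and take $v$ far enough along the sequence. Then $0\le v\le j+1$ on $B(5/2)$, the bounds (4.2) hold with a larger $C$, and the set $E=E_j\cap\{v\le1\}$ satisfies
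$$m\le\mu(E)\le e^2m.$$

Put $\varphi=\Theta(v)$. Then
$$i\partial\bar\partial\varphi\ge0.2\,j^{-3/2}\,i\partial v\wedge\bar\partial v-2\omega.\tag{4.3}$$
Write $\|\cdot\|$ for the norm of $L^2(B(5/2),e^{-\varphi}d\mu)$, and $\bar\partial^*_\varphi$ for the corresponding formal adjoint of $\bar\partial$.

**An approximately holomorphic function.** Let $0\le\eta\le1$ be Lipschitz, equal to $1$ on $B(1+1/j)$ and to $0$ outside $B'$, with $|\nabla\eta|\le j^2$. Put $f_0=\eta\,\chi(v)$ and $\Lambda=j^6$. Let $f\in H_0^1(B(5/2);\mathbb C)$ minimize
$$\mathcal E=\|\bar\partial f\|^2+\Lambda\|f-f_0\|^2.$$
The minimizer exists because, on a Kähler manifold, $\int|\partial f|^2d\mu=\int|\bar\partial f|^2d\mu$ for $f\in H^1_0$. It belongs to $H^2_{\rm loc}$ and satisfies
$$\bar\partial^*_\varphi\bar\partial f=\Lambda(f_0-f),\qquad\mathcal E=\int\langle\bar\partial f,\bar\partial f_0\rangle e^{-\varphi}d\mu.\tag{4.4}$$
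The second identity follows by testing the first against $f-f_0$.

For a compactly supported $(0,1)$-form $\beta$, the Bochner–Kodaira inequality reads
$$\int(\mathrm{Ric}+i\partial\bar\partial\varphi)(\beta^\sharp,\overline{\beta^\sharp})\,e^{-\varphi}d\mu\le\|\bar\partial\beta\|^2+\|\bar\partial_\varphi^*\beta\|^2.$$
Take $\beta=\zeta\bar\partial f$, where $\zeta$ is a cutoff function supported in $B(5/2)$, equal to $1$ on $B(2)$, with $|\nabla\zeta|\le C$. Put $X=\langle\bar\partial f,\bar\partial v\rangle$. From $\mathrm{Ric}\ge0$, (4.3) and (4.4) we get
$$\|\zeta X\|^2\le Cj^{3/2}\big(\|\bar\partial f\|^2+\Lambda^2\|f-f_0\|^2\big)\le Cj^{3/2}\Lambda\mathcal E.\tag{4.5}$$

The second identity in (4.4) gives
$$\mathcal E\le\|\zeta X\|\,\|\eta\chi'(v)\|+\|\bar\partial f\|\,\|\chi(v)\bar\partial\eta\|.$$
Together with (4.2) and (4.5), this yields
$$\mathcal E\le C\big(j^{5/2}\Lambda e^{-\sqrt j/40}+j^5\big)m\le Cj^5m.\tag{4.6}$$
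In particular $\|f-f_0\|^2\le Cm/j$. On $E$ we have $f_0=1$ and $\varphi\le2$. So, if $j_0$ is large,
$$\int_E|f|^2d\mu\ge m/2.\tag{4.7}$$

**The contradiction.** The unweighted Laplacian of $f$ is given by
$$-\tfrac12\Delta f=\bar\partial^*\bar\partial f=\Lambda(f_0-f)-\Theta'(v)X.$$
By (4.2), (4.5) and (4.6),
$$\|f\|^2+\|\bar\partial f\|^2+\|\zeta\Delta f\|^2\le Cj^{13}m.$$
Since $me^\varphi\le Ce^{-\sqrt j/5}$, removing the weight gives
$$\int_{B(2)}\big(|f|^2+|\nabla f|^2+|\Delta f|^2\big)d\mu\le Cj^{13}e^{-\sqrt j/5}.$$

Since $\mathrm{Ric}\ge0$, there is a cutoff function $\rho$ supported in $B(2)$ and equal to $1$ on $B(3/2)$, with $|\nabla\rho|+|\Delta\rho|\le C$ [CC, Theorem 6.33]. Then $g=(1-\Delta)(\rho f)$ satisfies
$$\|g\|_{L^2(\mu)}^2\le Cj^{13}e^{-\sqrt j/5},\qquad\rho f=\int_0^\infty e^{-t}e^{t\Delta}g\,dt.$$

By the Li–Yau estimate [LY] and volume comparison, the heat kernel satisfies
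$$H(x,x,2t)\le\frac C{\operatorname{Vol}B(x,\sqrt t)}\le\frac{C(1+t^{-2})}{\operatorname{Vol}B(1)}\qquad(x\in B(2)).$$
This is where we use the dimension. It follows that $|e^{t\Delta}g|\le C(1+t^{-1})\|g\|_{L^2(\mu)}$ on $E$. The heat semigroup also contracts $L^2$, so
$$\|e^{t\Delta}g\|_{L^2(E,\mu)}\le\min\{1,\ C\sqrt m\,(1+t^{-1})\}\,\|g\|_{L^2(\mu)}.$$
Integrating in $t$, and splitting the integral at $t=\sqrt m$, we obtain
$$\int_E|f|^2d\mu\le Cm\log^2(1/m)\,\|g\|^2_{L^2(\mu)}\le Cj^{15}e^{-\sqrt j/5}\,m.$$
For large $j_0$ this contradicts (4.7). Part (1) follows.

### Part (2)

Let $u$ be a nonconstant psh function. Rescale so that $u$ is nonconstant on $B(1)$. Put $M_k=\sup_{B(8^k)}u$ and $d_k=M_{k+1}-M_k$. The maximum principle gives $d_k>0$.

Fix $k\ge1$ and let $R=8^k$. The function $w=M_{k+1}-u$ is nonnegative and superharmonic on $B(8R)$. Moser's weak Harnack inequality, which holds uniformly when $\mathrm{Ric}\ge0$ [SC], gives
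$$\int_{B(3R)}w\le C\operatorname{Vol}B(R)\,\inf_{B(R)}w=Cd_k\operatorname{Vol}B(R).$$
So part (1) applies to $-w/(C_1d_k)$, with $C_1$ an absolute constant.

By volume comparison, $\operatorname{Vol}B(1)/\operatorname{Vol}B(R)\ge8^{-4k}>e^{-9k}$. Part (1) with $j=9k$ therefore gives a point of $B(1)$ where $w<9kC_1d_k$. Hence $M_k-M_0\le9C_1k\,d_k$. With $\delta=1/(9C_1)$, this says
$$M_{k+1}-M_0\ge(1+\delta/k)(M_k-M_0).$$
Thus $\liminf_{k\to\infty}k^{-\delta}M_k>0$, which rules out $u\le o((\log r)^\delta)$. ∎

## 5. Sharpness of the curvature bound

The following application of standard $L^2$ methods is in the spirit of [Ni, NST]. It is included only to show that the curvature decay in Theorem A is optimal.

**Proposition.** *Let $M$ be a complete noncompact Kähler manifold with $\mathrm{Ric}\ge0$, and with $\mathrm{Ric}>0$ at some point. Suppose the average of the scalar curvature over $B(r)$ is $O(r^{-2})$. Then every psh function $u\le o(\log r)$ is constant.*

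*Proof.* Replacing $u$ by $\max(u,c)$ for arbitrary $c$, we may assume that $u$ is finite everywhere.

The decay hypothesis gives a solution of $\operatorname{tr}i\partial\bar\partial\rho=\operatorname{tr}\mathrm{Ric}$ with $\rho\le C\log(r+2)$; see [NST] and [NT, §6]. For a holomorphic section $s$ of $K_M^{-k}$, the function $N(s)=|s|^2e^{k\rho}$ is subharmonic. By the mean value inequality and Li's dimension estimate [L], the space
$$\mathcal H_{k,d}=\Big\{s:\int N(s)(1+r)^{-d}<\infty\Big\}$$
is finite-dimensional, and $N(s)=O(r^d)$ for each of its elements.

The $L^2$ estimate on complete Kähler manifolds [D] gives $L^2$ sections $s_0,\dots,s_n$ of some $K_M^{-k}$ whose ratios are coordinates at one point. The singular metric $|\cdot|^2/\sum|s_i|^2$ has semipositive curvature. It is smooth with positive curvature on an open set $U$ of full measure.

Fix $x\in U$. Choose $l$ so large that the $l$-th power of this metric absorbs a cut-off weight $n\log|z-x|^2$. Local Ohsawa–Takegoshi extension from $x$, followed by the same $L^2$ estimate, gives for each $j\ge1$ a section $\sigma_j$ of $K_M^{-lk}$ with
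$$|\sigma_j(x)|=1,\qquad\int\frac{N(\sigma_j)}{(\sum_iN(s_i))^l}\,e^{-ju}\le Ce^{-ju(x)}.$$
Here $C$ is independent of $j$.

Since $ju\le\log(1+r)+C_j$, all the $\sigma_j$ lie in a single space $\mathcal H_{lk,d}$. All norms on this space are equivalent. So for every ball $B$,
$$1\le C_B\int_B|\sigma_j|^2\le C_B'\,e^{j(\sup_Bu-u(x))}.$$
Letting $j\to\infty$ and shrinking $B$ to an arbitrary point gives $u(x)=\inf_Mu$. Thus $u$ is constant on $U$, and hence on $M$. ∎
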